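# A maximum principle for quasi-isometries of horospherical products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ferragut proved that quasi-isometries between horospherical products of admissible hyperbolic spaces with unequal growth exponents are close to product maps. We give a short proof without coarse differentiation. Its core is an elementary fact: a bi-Lipschitz bijection between horospherical products of branching real trees preserves height level sets. Up to an exchange of factors, the conclusion needs no measures, no homogeneity and no condition on exponents. In particular, the same proof covers Sol and the lamplighter graphs.

## 1. Introduction

### Setting

A *factor* is a proper, geodesically complete Busemann space $X$ with $\delta$-slim triangles ($\delta>0$), together with a point $a\in\partial X$. Its *height* $h$ is the negative of a Busemann function at $a$, and is 1-Lipschitz.

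Each $x\in X$ is the origin of a unique ray $t\mapsto x^t$ to $a$, and $h(x^t)=h(x)+t$. The function $t\mapsto d(x^t,y^t)$ is convex and bounded, hence nonincreasing. A *vertical line* is a geodesic line with one end at $a$, parametrised by height. Every point lies on one.

The *horospherical product* of two factors is
$$X\bowtie Y=\{(x,y)\in X\times Y: h(x)+h(y)=0\},\qquad h(x,y):=h(x).$$
In [F] it carries the length metric induced by a norm of $(d_X,d_Y)$. We use $d=\max(d_X,d_Y)$, which is bi-Lipschitz equivalent to that metric by Lemma 5(a). The *flip* $(x,y)\mapsto(y,x)$ is an isometry $X\bowtie Y\to Y\bowtie X$ that negates height.

For vertical lines $\xi$ in $X$ and $\eta$ in $Y$, the maps
$$\gamma_{\xi\eta}(t)=(\xi(t),\eta(-t)),\qquad \iota_\eta(x)=(x,\eta(-h(x)))$$
embed $\mathbb R$ and $X$ isometrically in $X\bowtie Y$. The $\gamma_{\xi\eta}$ are the *vertical lines* of the product.

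Write $D_r(x)=\{y\in X:h(y)=h(x),\ d(x,y)\le r\}$. Following [F, Definition 3.1], a factor is *admissible with exponent $m>0$* if its horospheres $h^{-1}(t)$ carry Borel measures $\mu_t$ such that:

- **(E2)** for some $M\ge 288\delta$, we have $\mu_{h(x)}(D_M(x))\asymp 1$ for all $x$;
- **(E3)** for $s\le t$ and measurable $U\subset h^{-1}(t)$, we have $\mu_s\{x\in h^{-1}(s):x^{t-s}\in U\}\asymp e^{m(t-s)}\mu_t(U)$.

The implied constants are positive and depend only on $X$. Condition (E1) of [F] assembles the $\mu_t$ into a measure on $X$, which we do not need.

A map $\Phi:X\bowtie Y\to X'\bowtie Y'$ is *$C$-close to a product* if there are quasi-isometries $\Phi^X:X\to X'$ and $\Phi^Y:Y\to Y'$ such that $(\Phi^X,\Phi^Y)$ maps $X\bowtie Y$ into $X'\bowtie Y'$ and is within distance $C$ of $\Phi$.

**Theorem 1** (Ferragut [F, Theorems A, B and 4.1]). *Let $X,Y,X',Y'$ be admissible, with exponents $m>n$ and $m'>n'$. Every $(k,c)$-quasi-isometry $\Phi:X\bowtie Y\to X'\bowtie Y'$ is $C$-close to a product, where $C$ depends only on $k,c$ and the spaces. If such a $\Phi$ exists, then $m/n=m'/n'$.*

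### Previous results

Farb and Mosher [FM] treated the solvable Baumslag–Solitar groups. Eskin, Fisher and Whyte introduced coarse differentiation and treated the Sol geometries and Diestel–Leader graphs, first with unequal exponents [EFW1] and then, by a substantial further argument, with equal exponents [EFW2]. Peng [P] extended their method to nondegenerate unimodular split abelian-by-abelian Lie groups. See [DFX] for its use in SOL-like groups.

Ferragut's proof of Theorem 1 follows [EFW1]. It uses coarse differentiation, box tilings, measures on families of geodesics, product maps defined on most of most boxes, and a gluing argument. It is the only proof I know in this generality, and the recent paper [DN] uses the theorem as an input.

A recent OpenAI preprint [O] proves bounded height control for self-quasi-isometries of all simply connected unimodular real-triangulable Lie groups, using ergodic theory and reduced cohomology. That result does not cover Theorem 1.

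### What is new

We give a new proof of Theorem 1, through a more general statement. Call a factor *bushy* if there is $R$ such that every point $x$ has a *companion* $\tilde x$ with
$$h(\tilde x)=h(x),\qquad 4\delta<d(x,\tilde x)\le R.$$
Admissible factors are bushy by Lemma 5(c).

**Theorem 2.** *Let $X,Y,X',Y'$ be bushy factors, and let $\Phi:X\bowtie Y\to X'\bowtie Y'$ be a $(k,c)$-quasi-isometry. Then $\Phi$, or $\Phi$ followed by the flip, is $C$-close to a product. The constant $C$ depends only on $k,c$ and the spaces.*

To my knowledge, Theorem 2 is new in this generality, as is Theorem 3 below on real trees. Section 2 proves Theorem 3. Sections 3 and 4 deduce Theorem 2. Section 5 excludes the flip by a packing count, which gives Theorem 1.

### Tools and credit

No result of [F], [EFW1] or [EFW2] is used. Beyond the basic properties of factors recalled above, we use three textbook facts; see [BH, Chapter III.H] and [DK, Chapters 10–11].

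- **Cones.** An asymptotic cone of a geodesic hyperbolic space is a real tree. A sequence of $(k,c)$-quasi-isometries respecting base points induces a $k$-bi-Lipschitz bijection of cones.
- **Morse lemma.** In a proper geodesic hyperbolic space, any two distinct boundary points are joined by a geodesic line. A quasi-geodesic line has two distinct endpoints. Its Hausdorff distance from any geodesic line with these endpoints is bounded in terms of its constants and $\delta$.
- **Maps of the line.** A quasi-isometric embedding $\phi:\mathbb R\to\mathbb R$ is coarsely onto. Exactly one of $\phi$ and $-\phi$ is *increasing*, in the sense that $s\le t$ implies $\phi(s)\le\phi(t)+C$. The constants depend only on those of $\phi$.

The self-improvement argument in Lemma 4 is in the spirit of Johnson–Schechtman [JS] and Kloeckner [K]. It takes the place of coarse differentiation. Boxes, the strategy of improving sublinear height control to bounded control, and the use of volume to determine the height scaling appear in [EFW1] and [F]. The description of the cones as products of real trees is known in the homogeneous case [C].

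## 2. Products of real trees

In this section a *tree* is a real tree $T$ with a function $h:T\to\mathbb R$ and a family of geodesic lines, called vertical, with the following properties. The lines cover $T$, each satisfies $h(\xi(t))=t$, and any two agree for all large $t$. Products $T_1\bowtie T_2$ are defined as above.

Each $x\in T$ has a unique *ancestor* $x^t$ at height $h(x)+t$, for every $t\ge0$. If $v=x^t$, we write $x\le v$ and call $x$ a *descendant of $v$ at depth $t$*. Let $x\vee z$ denote the lowest common ancestor of $x$ and $z$. The arc from $x$ to $z$ goes up to $x\vee z$ and then down. Every path from $x$ to $z$ contains this arc, so:

> **(P)** A path from $x$ to $z$ passes through $x\vee z$. If $h(z)\ge h(x)+t$ with $t\ge 0$, it passes through $x^t$.

The tree is *branching* if every point has at least two descendants at every positive depth.

**Theorem 3.** *Let $f:T_1\bowtie T_2\to T_1'\bowtie T_2'$ be a bi-Lipschitz bijection between products of branching trees. Then $h\circ f$ is constant on every level set of $h$.*

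We first show that if all descendants of $v$ at some depth have images below a given point of $T_1'$, then so does $v$.

**Lemma 4.** *Let $T$ be a branching tree, and let $g=(g_1,g_2):T\to T_1'\bowtie T_2'$ be a $K$-bi-Lipschitz embedding, $K\ge1$. Fix $z\in T_1'$ and put $F(x)=h(g_1(x)\vee z)$. Then for all $v\in T$ and $L>0$,*
$$F(v)\le\sup\{F(x):x^L=v\}.$$

*Proof.* Let $\ell$ be the upward ray from $z$, and put $u=h\circ g_1=-h\circ g_2$. The map $x'\mapsto x'\vee z$ is the nearest-point projection onto $\ell$. It is 1-Lipschitz, and it is locally constant off $\ell$. Hence $F$ is $K$-Lipschitz, $F$ is constant on any segment whose $g_1$-image misses $\ell$, and
$$F(x)=u(x)+d(g_1(x),\ell).$$

The *loss* along a descending segment from $v$ to $x$ is $F(v)-F(x)$. Call $\lambda\in(0,K]$ *feasible* if, for every $v$ and every $L>0$, some descending segment of length $L$ from $v$ has loss at most $\lambda L$. The number $K$ is feasible. It suffices to show that the feasible numbers have infimum $0$.

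**Claim.** *If $\lambda$ is feasible and $N=\lceil 6K^3/\lambda\rceil$, then $(1-\frac1{2N})\lambda$ is feasible.*

The claim proves the lemma. Indeed, if the infimum were positive, then $N$ would stay bounded, and iterating the claim would give feasible numbers tending to $0$.

To prove the claim, fix $v$ and $L$. Write $L=\varepsilon+Nr$ with $\varepsilon=\lambda r/(2K)\le r/2$. Choose two distinct descendants of $v$ at depth $\varepsilon$. From each, descend by $N$ successive *steps* of length $r$, each with loss at most $\lambda r$. This gives descending segments $\sigma_1,\sigma_2$ of length $L$ from $v$, ending at points $x_1,x_2$. Since $Nr\le L$, it is enough to show that one of them has loss at most $(N-\frac12)\lambda r$.

*Case 1: the $g_1$-image of some step misses $\ell$.* That step has loss zero. The segment containing it has loss at most
$$K\varepsilon+(N-1)\lambda r=(N-\tfrac12)\lambda r.$$

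*Case 2: the $g_1$-image of every step meets $\ell$.* Then
$$d(g_1(x),\ell)\le 2Kr\qquad\text{for all }x\in\sigma_1\cup\sigma_2. \tag{1}$$
Suppose that both losses exceed $(N-\frac12)\lambda r$, which is at least $5K^3r$. By (1),
$$u(x_i)\le F(x_i)<F(v)-5K^3r\le u(v)-3K^3r.$$
So both paths $g_2(\sigma_i)$ climb by more than $s=3K^3r$. By (P), there are points $p_i\in\sigma_i$ with
$$g_2(p_1)=g_2(p_2)=g_2(v)^s.$$

The points $g_1(p_1)$ and $g_1(p_2)$ then have equal height. By (1), their ancestors $2Kr$ higher lie on $\ell$, and so coincide. Therefore $d(g(p_1),g(p_2))\le4Kr$, and $d(p_1,p_2)\le4K^2r$.

On the other hand, $d(v,p_i)\ge s/K=3K^2r$, and the two segments separate within distance $\varepsilon$ of $v$. Thus $d(p_1,p_2)\ge6K^2r-2\varepsilon\ge5K^2r$, a contradiction. ∎

*Proof of Theorem 3.* Let $f=(f_1,f_2)$ be $K$-bi-Lipschitz, and put $u=h\circ f$. For $v\in T_1$ and $w\in T_2$ with $L=h(v)+h(w)>0$, consider the *box*
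$$Q=Q(v,w)=\{(x,y)\in T_1\bowtie T_2:x\le v,\ y\le w\}.$$
Its *top* is $A=Q\cap\{x=v\}$ and its *bottom* is $B=Q\cap\{y=w\}$. Any $(x,w)\in B$ is joined to any $(v,y)\in A$ by the vertical segment $t\mapsto(x^t,y^{L-t})$, $0\le t\le L$, which lies in $Q$.

It suffices to prove that $u$ is constant on the top and on the bottom of every box. Indeed, distinct points $(x,y)$ and $(x,\tilde y)$ lie in the top of $Q(x,y\vee\tilde y)$. Distinct points $(x,\tilde y)$ and $(\tilde x,\tilde y)$ lie in the bottom of $Q(x\vee\tilde x,\tilde y)$.

Fix a box $Q$. It is bounded, so $S=\sup_Qu$ and $I=\inf_Qu$ are finite.

**Step 1: a maximum principle.** For $p=(x,y)\in Q$, put $\rho(p)=\min(d(x,v),d(y,w))$. The closed ball of radius $\rho(p)$ about $p$ lies in $Q$. Since $f$ is onto, $f(Q)$ contains the closed ball of radius $\rho(p)/K$ about $f(p)$. Moving along a vertical line through $f(p)$ gives
$$I+\rho(p)/K\le u(p)\le S-\rho(p)/K. \tag{2}$$
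In particular $I<S$. Also, $p$ is within distance $\rho(p)$ of $A\cup B$, and $u$ is Lipschitz. So (2) implies
$$S=\sup_{A\cup B}u,\qquad I=\inf_{A\cup B}u.$$

**Step 2: if $\sup_Bu<S$, then $u\equiv S$ on $A$.** By Step 1, $\sup_Au=S$. Fix $q\in A$ and put $z=f_1(q)$. For any $(v,y)\in A$, choose a vertical line $\eta$ through $y$. The map $\iota_\eta$ sends $v$ to $(v,y)$, and sends the descendants of $v$ at depth $L$ into $B$. Lemma 4, applied to $g=f\circ\iota_\eta$, gives
$$u(v,y)\le h(f_1(v,y)\vee z)\le\sup_{p\in B}h(f_1(p)\vee z).$$
Hence the right-hand side is at least $S$.

By (P), the $f_1$-image of the vertical segment from $p\in B$ to $q$ passes through $f_1(p)\vee z$. We can therefore choose $p_j\in B$, and $o_j$ on the vertical segment from $p_j$ to $q$, such that $u(o_j)\to S$. By (2),
$$\min\big(d(o_j,p_j),d(o_j,q)\big)=\rho(o_j)\to0.$$
Since $u(p_j)\le\sup_Bu<S$, the distances $d(o_j,p_j)$ are bounded away from $0$ for large $j$. So $o_j\to q$, and $u(q)=S$.

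**Step 3: if $\sup_Au\ne\sup_Bu$, then $u$ is constant on $A$ and on $B$.** Flipping the source exchanges $A$ and $B$, so we may assume $\sup_Bu<S$. By Step 2, $u\equiv S$ on $A$. In particular $\inf_Au>I$.

Now flip both the source and the target. This exchanges $A$ with $B$ and replaces $u$ by $-u$. Step 2 then gives $u\equiv I$ on $B$.

**Step 4: the remaining case, $\sup_Au=\sup_Bu=S$.** Let $0<r<L/2$. Choose $(v,y)\in A$ with $u(v,y)>S-r/K$, and put $w_r=y^{L-r}$.

The smaller box $Q(v,w_r)\subset Q$ contains $(v,y)$ in its top. On its bottom $B_r$ we have $\rho=r$, so $u\le S-r/K$ there by (2). Step 3 therefore applies to the smaller box, and $u$ is constant on $B_r$.

Every $(x,w)\in B$ is at distance $r$ from $(x^r,w_r)\in B_r$. So $u$ varies by at most $2Kr$ on $B$. Letting $r\to0$ shows that $u$ is constant on $B$. By symmetry, it is constant on $A$. ∎

## 3. Three elementary estimates

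**Lemma 5.** *Let $X$ and $Y$ be factors.*

*(a) The length metric on $X\bowtie Y$ induced by a norm of $(d_X,d_Y)$ is bi-Lipschitz equivalent to $d=\max(d_X,d_Y)$.*

*(b) If $x,y\in X$ have equal height and $t\ge\frac12d(x,y)+3\delta$, then $d(x^t,y^t)\le4\delta$.*

*(c) If $X$ is admissible with exponent $m$, then $\mu_{h(x)}(D_r(x))\asymp e^{mr/2}$ for all $x$ and all $r\ge M$. Moreover, $X$ is bushy.*

*Proof.* (a) Norms on $\mathbb R^2$ are equivalent. So it suffices to join $p=(x,y)$ to $q=(\tilde x,\tilde y)$ by a path of $d$-length at most $3d(p,q)$.

Move $x$ to $\tilde x$ along a geodesic, while the second coordinate slides along a vertical line through $y$. We arrive at a point $(\tilde x,y_1)$ with $d(y_1,\tilde y)\le2d(p,q)$. Then move $y_1$ to $\tilde y$ along a geodesic, while the first coordinate slides along a vertical line through $\tilde x$. This ends at $q$.

(b) The quadrilateral with vertices $x,y,y^T,x^T$ is $2\delta$-slim. On $[x,y]$ the height is at most $h(x)+\frac12d(x,y)$. On $[x^T,y^T]$ it is at least $h(x)+T-\frac12d(x,y)$. For large $T$, the point $x^t$ is therefore within $2\delta$ of some $y^s$. Comparing heights gives $|s-t|\le2\delta$.

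(c) Let $P_t$ be the set of points $y$ at height $h(x)$ with $y^t\in D_M(x^t)$. By (E2) and (E3), its measure is $\asymp e^{mt}$. The triangle inequality and (b) give
$$P_{(r-M)/2}\subset D_r(x)\subset P_{r/2+3\delta},$$
which proves the estimate. For a large $R$ independent of $x$, the disc $D_R(x)$ has greater measure than $D_M(x)$. Any point of $D_R(x)\setminus D_M(x)$ is a companion of $x$. ∎

Let $\xi$ and $\tilde\xi$ be vertical lines through a point $x$ and through a companion $\tilde x$. Since $d(x,\tilde x)>4\delta$, part (b) shows that these lines diverge downwards:
$$d(\xi(s),\tilde\xi(s))\ge2(h(x)-s)-6\delta\qquad\text{for all }s\in\mathbb R. \tag{3}$$

## 4. Proof of Theorem 2

From now on, $C$ denotes constants depending only on $k,c$ and the four spaces, and $\approx$ means "within distance $C$". Write $\Phi=(\Phi_1,\Phi_2)$ and $u=h\circ\Phi$.

**Step 1: for every vertical line $\gamma$ of $X\bowtie Y$,**
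$$|u(\gamma(s))-u(\gamma(t))|\ge|s-t|/C-C. \tag{4}$$

Suppose that no $C$ works for all $(k,c)$-quasi-isometries. Then there are such maps $\Phi^{(j)}$, and points $p_j,q_j$ on a common vertical line, with
$$d_j:=d(p_j,q_j)\to\infty,\qquad |h(\Phi^{(j)}p_j)-h(\Phi^{(j)}q_j)|/d_j\to0.$$
Take asymptotic cones of the four factors at the scales $d_j$, based at the coordinates of $p_j$ and of $\Phi^{(j)}p_j$. Normalise the heights to vanish at the base points, and divide them by $d_j$. We obtain real trees $T_1,T_2,T_1',T_2'$ with height functions.

Limits of vertical lines cover these trees, and by Lemma 5(b) any two limit lines agree at large heights. By (3), every point lies on two limit lines that are disjoint below it. So all four are branching trees in the sense of Section 2.

The cone of $X\bowtie Y$ is $T_1\bowtie T_2$. Indeed, if $h(x_j)+h(y_j)=o(d_j)$, then sliding $y_j$ by $o(d_j)$ along a vertical line makes the sum zero. The same holds in the target.

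The maps $\Phi^{(j)}$ thus induce a bi-Lipschitz bijection $f:T_1\bowtie T_2\to T_1'\bowtie T_2'$. The limits of $p_j$ and $q_j$ have heights differing by $1$, while their images have equal height. This contradicts Theorem 3 for $f^{-1}$.

**Step 2: vertical lines are sent close to vertical lines.** By (4), the maps $u\circ\gamma_{\xi\eta}:\mathbb R\to\mathbb R$ are quasi-isometries with uniform constants.

Changing $\xi$ moves $\gamma_{\xi\eta}$ by a bounded amount on $[0,\infty)$. Changing $\eta$ moves it by a bounded amount on $(-\infty,0]$. Hence the maps $u\circ\gamma_{\xi\eta}$ are all increasing or all decreasing. After flipping the target if necessary, assume that they are all increasing.

By (4), $\Phi_1\circ\gamma_{\xi\eta}$ is a quasi-geodesic in $X'$ with uniform constants. Its height tends to $+\infty$ as $t\to+\infty$, so its forward endpoint is the distinguished point of $\partial X'$. (A quasi-geodesic ray with any other endpoint stays near the lower half of a vertical line.) Its backward endpoint does not depend on $\eta$. By the Morse lemma, it stays within $C$ of a vertical line $\xi'$, which we choose to depend only on $\xi$.

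Likewise, $\Phi_2\circ\gamma_{\xi\eta}$ stays within $C$ of a vertical line $\eta'$ depending only on $\eta$. Comparing heights, we get
$$\Phi(p)\approx\gamma_{\xi'\eta'}(u(p))\qquad\text{for all }p\text{ on }\gamma_{\xi\eta}. \tag{5}$$

**Step 3: $u$ is coarsely a function of height.** Let $(x,y_1)$ and $(x,y_2)$ have height $t$, and put $u_i=u(x,y_i)$. Choose vertical lines $\xi$ through $x$, $\tilde\xi$ through a companion $\tilde x$, and $\eta$ through $y_2$. Since $\Phi(x,y_1)\approx\Phi(\tilde x,y_1)$, formula (5) gives $\xi'(u_1)\approx\tilde\xi'(u_1)$.

By coarse surjectivity on $\mathbb R$, there are $s,\tilde s$ with
$$u(\gamma_{\xi\eta}(s))\approx u_1\approx u(\gamma_{\tilde\xi\eta}(\tilde s)).$$
By (5), $\Phi$ sends both $\gamma_{\xi\eta}(s)$ and $\gamma_{\tilde\xi\eta}(\tilde s)$ within $C$ of $\gamma_{\xi'\eta'}(u_1)$. These two points are therefore close to each other, so $s\approx\tilde s$ and $\xi(s)\approx\tilde\xi(s)$.

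Now (3) gives $s\ge t-C$. Since $u\circ\gamma_{\xi\eta}$ is increasing,
$$u_2=u(\gamma_{\xi\eta}(t))\le u(\gamma_{\xi\eta}(s))+C\le u_1+C.$$
By symmetry, $u(x,y_1)\approx u(x,y_2)$.

Flipping both the source and the target gives $u(x_1,y)\approx u(x_2,y)$ in the same way. Any two points of equal height differ by one change in each coordinate. Hence
$$u\approx\tau\circ h, \tag{6}$$
where $\tau=u\circ\gamma_0$ for one fixed vertical line $\gamma_0$. This $\tau$ is an increasing quasi-isometry of $\mathbb R$.

**Step 4: the product map.** Choose a vertical line $\xi_x$ through each $x\in X$, and a vertical line $\eta_y$ through each $y\in Y$. Define
$$\Phi^X(x)=\xi_x'\big(\tau(h(x))\big),\qquad \Phi^Y(y)=\eta_y'\big(-\tau(-h(y))\big).$$
Then $(\Phi^X,\Phi^Y)$ maps $X\bowtie Y$ into $X'\bowtie Y'$. By (5) and (6), it is within $C$ of $\Phi$.

For any fixed $\eta$, (5) and (6) also give $\Phi\circ\iota_\eta\approx\iota_{\eta'}\circ\Phi^X$. Since $\iota_\eta$ and $\iota_{\eta'}$ are isometric embeddings, $\Phi^X$ is a quasi-isometric embedding. It is coarsely onto because $\Phi$ is coarsely onto and $X'\bowtie Y'$ projects onto $X'$. The same argument applies to $\Phi^Y$. ∎

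## 5. Proof of Theorem 1

Let the four factors be admissible, for the moment with arbitrary exponents. They are bushy, so Section 4 applies. We show that **if no flip is needed in Step 2, then $m/n=m'/n'$**.

In this case $h\circ\Phi^X=\tau\circ h$. By (5) and (6), $\Phi^X(\xi(t))\approx\xi'(\tau(t))$ for every vertical line $\xi$ and every $t$.

Let $x\in X$ have height $s$, let $r\ge M$, and put $\Delta=|\tau(s+r)-\tau(s)|$. For $y\in D_{2r}(x)$, Lemma 5(b) gives $d(x^r,y^r)\le10\delta$. Passing through the images of $x^r$ and $y^r$, we obtain $d(\Phi^Xx,\Phi^Xy)\le2\Delta+C$. Thus
$$\Phi^X(D_{2r}(x))\subset D_{2\Delta+C}(\Phi^Xx).$$

Let $M'$ be the constant in (E2) for $X'$. Fix $R_1\ge M$ so large that points more than $R_1$ apart have $\Phi^X$-images more than $2M'$ apart. Let $E\subset D_{2r}(x)$ be a maximal set of points pairwise more than $R_1$ apart.

The $R_1$-discs about the points of $E$ cover $D_{2r}(x)$. The $M'$-discs about their images are disjoint and lie in $D_{2\Delta+C+M'}(\Phi^Xx)$. Lemma 5(c) therefore gives
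$$e^{mr}/C\le|E|\le Ce^{m'\Delta}.$$
Take logarithms, and apply the same argument to $\Phi^Y$. For all $s,t\in\mathbb R$ we obtain
$$m|t-s|\le m'|\tau(t)-\tau(s)|+C,\qquad n|t-s|\le n'|\tau(t)-\tau(s)|+C. \tag{7}$$

Section 4 also applies to a quasi-inverse $\bar\Phi$ of $\Phi$. It gives $h\circ\bar\Phi\approx\bar\tau\circ h$ for a quasi-isometry $\bar\tau$ of $\mathbb R$, which is decreasing if a flip is needed. But $\bar\tau\circ\tau\approx\mathrm{id}$, so $\bar\tau$ is increasing and no flip is needed.

Applying (7) to $\bar\Phi$, at the heights $\tau(s)$ and $\tau(t)$, gives the reverse inequalities up to an additive constant. Hence
$$\frac m{m'}=\lim_{t\to\infty}\frac{|\tau(t)-\tau(0)|}{t}=\frac n{n'},$$
as claimed.

Now assume $m>n$ and $m'>n'$. If $\Phi$ needed a flip, we could apply the claim to the flipped map $X\bowtie Y\to Y'\bowtie X'$. This would give $1<m/n=n'/m'<1$, which is impossible. So $\Phi$ itself is $C$-close to a product, and $m/n=m'/n'$. ∎

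## References

- **[BH]** M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- **[C]** Y. de Cornulier, Dimension of asymptotic cones of Lie groups, *J. Topol.* 1 (2008), 342–361.
- **[DFX]** T. Dymarz, D. Fisher and X. Xie, A Tukia-type theorem for nilpotent Lie groups and quasi-isometric rigidity of solvable groups, arXiv:2304.12498.
- **[DK]** C. Druţu and M. Kapovich, *Geometric Group Theory*, AMS Colloquium Publications 63, 2018.
- **[DN]** S. Deng and J. Ni, The modular function of a group quasi-isometric to a horospherical product, arXiv:2611.38766.
- **[EFW1]** A. Eskin, D. Fisher and K. Whyte, Coarse differentiation of quasi-isometries I: Spaces not quasi-isometric to Cayley graphs, *Ann. of Math.* 176 (2012), 221–260.
- **[EFW2]** A. Eskin, D. Fisher and K. Whyte, Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups, *Ann. of Math.* 177 (2013), 869–910.
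- **[F]** T. Ferragut, Geometric rigidity of quasi-isometries in horospherical products, *Algebr. Geom. Topol.* 26 (2026), 863–954; arXiv:2211.04093.
- **[FM]** B. Farb and L. Mosher, A rigidity theorem for the solvable Baumslag–Solitar groups, *Invent. Math.* 131 (1998), 419–451.
- **[JS]** W. B. Johnson and G. Schechtman, Diamond graphs and super-reflexivity, *J. Topol. Anal.* 1 (2009), 177–189.
- **[K]** B. Kloeckner, Yet another short proof of Bourgain's distorsion estimate, arXiv:1302.1738.
- **[O]** OpenAI, Quasi-isometric recognition of virtually polycyclic groups, preprint, 24 September 2026, github.com/openai/math.
- **[P]** I. Peng, Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II, *Geom. Topol.* 15 (2011), 1883–1925 and 1927–1981.
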